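\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cube}{\mathbb I}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Periodic approximation of conservative diffeomorphisms]{Periodic approximation of conservative diffeomorphisms without dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a volume-preserving $C^1$ diffeomorphism of a closed connected manifold is a $C^1$-limit of almost everywhere periodic diffeomorphisms if and only if it has no dominated splitting. This covers every diffeomorphism with zero metric entropy and answers a question of Avila, Crovisier and Wilkinson. We deduce that a $C^1$-generic conservative diffeomorphism with zero entropy is rigid, hence not mixing. The perturbations are long products of cut-off maps executed along orbits, as in the conservative Franks lemma.
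\end{abstract}

\maketitle

\section{Introduction}

Periodic transformations are dense among the measure-preserving ones, and for this reason a generic transformation is not mixing \cite{Ro}. Both facts also hold for volume-preserving homeomorphisms \cite{KS,La}. In the $C^1$ topology there is an obstruction, since a dominated splitting persists and forces the periodic points to have measure zero.

Avila, Crovisier and Wilkinson \cite{ACW}, building on \cite{Bo,BV}, showed that in the absence of this obstruction the Lyapunov exponents generically vanish. They asked whether every conservative diffeomorphism with zero entropy is $C^1$-approximated by diffeomorphisms whose periodic points have full measure \cite[Question 2]{ACW}. As they note, \cite{BDP,BC,Av} provide a dense set of periodic balls. These results give no lower bound on the measure of the balls. To our knowledge, the generic absence of mixing in zero entropy was also open, even on the two-sphere.

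In this paper we answer the question affirmatively in all dimensions. We start from the proof of the conservative Franks lemma by Alishah and Lopes Dias \cite{AL}. They factor the required map into simple ones, cut off each factor at a cost independent of the scale, and execute the factors consecutively along an orbit. They also use that a diagonal matrix becomes conjugate to a rotation when multiplied by a suitable rotation. We apply the same scheme to nonlinear maps, with a number of factors that is roughly logarithmic in their complexity.

The proof has three stages. Random products first send almost all orbits through a few tiny cubes. Next we place a periodic island beside each cube, and use it to make the cube circulate for a very long time. During this time we undo the return map.

Several other ideas are borrowed. Spreading a perturbation along an orbit goes back to Pugh \cite{Pu}, and cancelling expansion by exchanging directions to Ma\~n\'e and Bochi \cite{Bo}. Lemma~\ref{lem:ext} follows the method of \cite{Av}, Lemma~\ref{lem:slots} is in the spirit of \cite{BN}, and Lemma~\ref{lem:noise} in that of \cite{KH}. Deriving mixing from the two-point motion is standard for random flows \cite{DKK}. The commutator trick in Lemma~\ref{lem:exch} comes from the classical proofs of simplicity of transformation groups.

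\subsection{Organization of the paper}
The results are stated in section~\ref{sec:results}. Section~\ref{sec:prelims} constructs the Euclidean maps that we need and counts their factors. Section~\ref{sec:gates} carries out the first stage and section~\ref{sec:periodic} the other two. The theorems are proved in section~\ref{sec:proofs}.

\section{Statement of results}\label{sec:results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ with volume $m$ of total mass one. Let $\Diff^1_m(M)$ be the space of $C^1$ diffeomorphisms preserving $m$, with the $C^1$ topology. A \emph{dominated splitting} for $f$ is a nontrivial continuous invariant splitting $TM=E_1\oplus E_2$ such that $\|(Df^N|E_1)^{-1}\|\,\|Df^N|E_2\|<1$ at every point, for some $N$. We call $f$ \emph{almost everywhere periodic} if its periodic points have full measure.

\begin{theorem}\label{thm:main}
A map $f\in\Diff^1_m(M)$ is a limit of almost everywhere periodic maps in $\Diff^1_m(M)$ if and only if it has no dominated splitting. In particular, every $f$ with $h_m(f)=0$ is such a limit.
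\end{theorem}

Recall that $f$ is \emph{rigid} if there is a sequence $q_k\to\infty$ with $\varphi\circ f^{q_k}\to\varphi$ for all $\varphi\in L^2(m)$.

\begin{theorem}\label{thm:rigid}
A generic $f\in\Diff^1_m(M)$ either has a dominated splitting or is rigid. In the second case, which includes that of zero entropy, $f$ is not mixing and has singular spectrum. On a surface other than the torus only the second case occurs.
\end{theorem}

We use the following known facts.
\begin{enumerate}
\item[(F1)] A generic $f\in\Diff^1_m(M)$ either has a dominated splitting or has all Lyapunov exponents zero almost everywhere \cite[Theorem B]{ACW}.
\item[(F2)] A map has a dominated splitting if and only if all nearby maps have positive entropy \cite[Corollary 1]{ACW}.
\item[(F3)] A map with zero entropy is approximated by maps having a power equal to the identity on some ball (\cite{BDP,BC,Av}; see the introduction of \cite{ACW}).
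\item[(F4)] Smooth maps are dense in $\Diff^1_m(M)$ \cite{Av}.
\end{enumerate}

\section{Preliminaries}\label{sec:prelims}

\subsection{Definitions}

Maps preserve volume unless we say otherwise, and juxtaposition denotes composition. Each point of $M$ is the center of a volume-preserving chart, isometric at the center, with uniform bounds. Small balls, cubes and derivatives are read in these charts. The \emph{depth} of a point in a cube or ball is its distance to the boundary divided by the side or diameter. For a matrix $A$ we set $\lambda(A)=\log\max\{\|A\|,\|A^{-1}\|\}$.

Fix a small $\eps>0$, and a bound $\Lambda\ge3$ for $\|Dg^{\pm1}\|$ on a neighborhood of the map to be perturbed. Constants $C,c>0$ depend only on $M$, $\Lambda$ and $\eps$. The constant in $O(\eps)$ does not depend on $\eps$.

A \emph{letter} is a compactly supported smooth diffeomorphism $h$ of $\R^d$ with $\|Dh^{\pm1}-I\|\le\eps$. A \emph{word} of length $N$ is a product of $N$ letters, and it is supported in a set if all its letters are. Similarities conjugate letters to letters. A product of words of length $N$ with disjoint supports is again a word of length $N$.

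\begin{lemma}\label{lem:cut}
Let $0<w\le1/4$.
\begin{enumerate}
\item If $\|h-\id\|_{C^2}\le cw^2$ on the unit cube or ball, then a letter supported there agrees with $h$ at depth at least $w$.
\item Every rotation agrees on $B(0,1-w)$ with a word of length $C/w$ supported in $B(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h$ as an affine map composed with a map $h_1$ tangent to the identity at the center. The isotopy $h_1(tx)/t$ shows that $h$ is the time-one map of divergence-free fields $X_t$ with $\|X_t\|_{C^1}\le C\|h-\id\|_{C^2}$. Poincar\'e's formula gives $\iota_{X_t}dx=d\beta_t$ with the same bound for $\|\beta_t\|_{C^1}$. Replace $d\beta_t$ by $\chi\,d\beta_t+d\chi\wedge\beta_t$, where $\chi$ is a cut-off. For (2) take, as in \cite{AL}, the $N$-th power of $z\mapsto\exp(\chi(|z|)\xi/N)z$ with $\xi$ antisymmetric.
\end{proof}

A time $i$ is a \emph{slot} for $g$ and a ball $B$ if $Dg^i$ stays within $\eps$ of a fixed orthogonal matrix on $B$.

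\begin{lemma}\label{lem:real}
Let $i_1<\dots<i_N$ be slots for balls $B_1\supset\dots\supset B_N$. Assume $g^i(B_k)\subset U_i$ for $0\le i\le i_k$, where the $U_i$ are small disjoint balls. If $h_k$ is a letter supported in $B_k$, then $h_N\cdots h_1g$ is conjugate to a map $O(\eps)$-close to $g$. The conjugacy is smooth and supported in $\bigcup U_i$.
\end{lemma}

\begin{proof}
The maps $g^{i_k}h_kg^{-i_k}$ are $O(\eps)$-close to the identity and have disjoint supports. Let $\tilde g=g\prod_kg^{i_k}h_kg^{-i_k}$. On $U_i$ let $\Psi=g^ih_N\cdots h_kg^{-i}$, where $k$ is the first index with $i_k\ge i$. Then $\Psi\tilde g=h_N\cdots h_1g\Psi$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $B\Subset B'$ be concentric balls and $\psi$ a smooth map on $B'$ with $\sigma=\|\psi-\id\|_{C^1}$ small. Then $\psi|B$ extends to a smooth diffeomorphism supported in $B'$ and $O(\sigma)$-close to the identity in $C^1$.
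\end{lemma}

\begin{proof}
Let $\delta=\dist(\cdot,B)$. Mollify $\psi-\id$ with an even kernel, at a scale that vanishes for $\delta\le\delta_0/2$ and equals $\delta/10$ for $\delta\ge\delta_0$, and cut it off halfway to $\partial B'$. We get a map $\psi_1$ that need not preserve volume. If $\delta_0$ is small in terms of $\|\psi\|_{C^5}$, then $|D^j(\psi_1-\id)|=O(\sigma\delta^{1-j})$ on $B'\setminus B$ for $1\le j\le3$. Thus $\theta=\det D\psi_1-1$ has compact support in $B'\setminus\bar B$, integral zero, and $|D^j\theta|=O(\sigma\delta^{-j})$ for $j\le2$.

Split $\theta$ by a Whitney partition of unity. Pass the integral of each piece radially outwards from ball to ball, and finally to one fixed ball. A ball of size $\delta$ receives contributions from a region of volume $O(\delta^d)$. So $\theta$ becomes a sum of pieces with integral zero, supported in Whitney balls and obeying the same bounds. Solving the divergence equation in each ball gives $\operatorname{div}v=\theta$ with $|v|=O(\sigma\delta)$ and $|Dv|=O(\sigma)$. Moser's fields $-v/(1+t\theta)$ are then $O(\sigma)$ in $C^1$, and composing $\psi_1$ with their time-one map corrects the Jacobian.
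\end{proof}

\subsection{Random words}

Let $\cube=(0,1)^d$.

\begin{lemma}\label{lem:two}
For small $w$ there is a random word $B$ of length $C\log(1/w)$, supported at depth $\ge w^C$ in $\cube$, with the following property. If $x,y$ have depths and mutual distance at least $w$, the law of $(Bx,By)$ is within $w$ of Lebesgue measure on $\cube^2$ in total variation.
\end{lemma}

\begin{proof}
Write $\delta$ for the depth. For each $a\in\{10^{-1},10^{-4}\}$ take a family of balls $B(z,a\delta(z))$ whose halves cover $\cube$ and whose triples have bounded overlap. Independently for each ball, take the identity with probability $1/2$. Otherwise take a letter supported in the doubled ball and affine on the ball, the rescaled affine map having a fixed smooth law with positive density near the identity. The product $R$ of these maps, grouped into boundedly many families with disjoint supports, is uniformly bi-Lipschitz. A \emph{step} is $R$, $R^{-1}$ or $\id$ with probabilities $\frac14,\frac14,\frac12$. It defines a positive self-adjoint Markov operator $P$ on $L^2(\Omega)$, where $\Omega=\{(x,y)\in\cube^2\colon x\ne y\}$.

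Let $\xi=(x,y)$ and $s=\dist(\xi,\partial\Omega)$. We claim that $P(\xi',\cdot)\ge c\nu_\xi$ for all $\xi'\in B(\xi,cs)$, where $\nu_\xi$ is a probability with density at most $Cs^{-2d}$. Say $\delta(x)\ge\delta(y)$. If $|x-y|\le\delta(x)/200$, both points lie in one of the larger balls, and with probability $c$ no other nearby ball is active. As $\SL(d,\R)$ is transitive on nonzero vectors, we may take $\nu_\xi$ uniform on
\[
\{|x'-x|<c\delta(x),\ |(y'-x')-(y-x)|<c|y-x|\}.
\]
Otherwise two disjoint smaller balls move the points independently, and we take $\nu_\xi$ uniform on $B(x,c\delta(x))\times B(y,c\delta(y))$.

The domain $\Omega$ is a John domain. Indeed, let $o$ be the center of $\cube$ and $e=(x-y)/|x-y|$. Along the segment from $(x,y)$ to $(o+e/4,o-e/4)$ the distance to $\partial\Omega$ is at least $c$ times the length travelled, and these endpoints form a compact connected set. Take balls $W=B(\xi,cs)$ with bounded overlap whose halves cover $\Omega$. Boman's chain inequality for John domains \cite{Boj} (see also \cite{HMV}) states that
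\[
\inf_{k\in\R}\int_\Omega|u-k|^2\le C\sum_W\inf_{k\in\R}\int_W|u-k|^2 .
\]
By the claim, the right side is at most $C\iint|u(\xi)-u(\zeta)|^2P(\xi,d\zeta)\,d\xi=2C\langle u,(1-P)u\rangle$. So $P$ has a spectral gap.

One step changes $\dist(\xi,\partial\Omega)$ by a bounded factor. Hence after $N=C\log(1/w)$ steps the law has density at most $w^{-C}$, apart from a mass $(1-c)^N\le w/4$. After $C\log(1/w)$ more steps it is $w$-close to Lebesgue measure. The two points never reach depth $w^C$, so we may discard all balls below that depth.
\end{proof}

Let $G$ be a disjoint union of equal cubes and $R$ a measure-preserving bijection of $G$. The \emph{ideal process} is the Markov chain $x_0,y_0,x_1,y_1,\dots$ in which $y_i$ is uniform in the cube containing $x_i$, and $x_{i+1}=Ry_i$. It preserves Lebesgue measure.

\begin{lemma}\label{lem:mixer}
For large $K$ there is a random word $S$ of length $C\log K$, supported at depth $\ge K^{-C}$ in $G$, with the following property. For any $R$, the first $K$ steps of the orbit $y_i=Sx_i$, $x_{i+1}=Ry_i$ differ from those of the ideal process by at most $1/K$ in total variation, on average over $x_0\in G$.
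\end{lemma}

\begin{proof}
We treat the cubes of $G$ independently and rescale each to $\cube$. Divide it into cells of side $\sigma\approx K^{-10}$, and let $w=\sigma^{10d}$. Put $S=B''BB'$, where $B$ is given by Lemma~\ref{lem:two}, and $B',B''$ consist of independent rescaled copies of $B$ in every cell. For cells $e,e'$ let $p(e,e')=\sigma^{-d}m(Be\cap e')$. Applying Lemma~\ref{lem:two} to two independent points of $e$ gives $\E\sum_{e'}p(e,e')^2\le\sigma^d+Cw/\sigma$. By Cauchy--Schwarz, $\Delta(e)=\sum_{e'}|p(e,e')-\sigma^d|$ has mean at most $\sigma$.

Condition on $B$, and reveal the small copies as the orbit meets them. Suppose that $x_i$ has depth $\ge w$ in a cell $e$ where $B'$ is not yet revealed. Then $B'x_i$ is uniform in $e$ up to an error $w$. Up to an error $\Delta(e)+CK\sigma$, the point $BB'x_i$ lies at depth $\ge w$ in a uniformly distributed cell where $B''$ is not yet revealed, and so $y_i$ is uniform in $\cube$. In the stationary ideal process the position of $x_j$ within its cube is uniform and independent of the future. Therefore the supposition fails at time $i$ with probability at most $CK\sigma$. Coupling the two processes until the first failure gives a mean error $CK^2\sigma\le1/K$.
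\end{proof}

The letters of $S$ have $C^2$ norm at most $K^C/\rho$, where $\rho$ is the side of the cubes.

\subsection{Exchanges}

An \emph{exchange} of a cube is a bijection modulo null sets that is affine, with determinant one, on each chamber of a finite arrangement of hyperplanes. We extend it by the identity outside the cube. A family of exchanges is \emph{bounded} if the numbers of hyperplanes and the linear parts are bounded. Two maps \emph{agree up to $w$} on a set if they coincide on an open subset whose complement has measure at most $w$.

\begin{lemma}\label{lem:exch}
Let $\phi,\phi'$ range in a bounded family of exchanges of $\cube$. There are words of length $C\log(1/w)$, supported in a fixed ball, that agree up to $w$
\begin{enumerate}
\item with $\phi$ on $\cube$,
\item with the commutator $[\phi,\phi']$ on all of $\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first separate the two halves of $\{w\le|x|\le1,\ |y|\le1\}\subset\R^2$. Let $u$ be an odd diffeomorphism of $\R$ with $u(x)=2x$ on $[0,2]$, $u(x)\ge x$ for $x\ge0$, and $u(x)=x$ for $x\ge6$. A fixed word equals $(u(x),y/u'(x))$ on a wide strip $|y|\le C$. Apply its copies rescaled by $2^{-k}$ for $k=0,\dots,N-1$, where $4^N\ge1/w$. A point is mapped by $(2x,y/2)$ as long as $|x|\le2^{-k}$, and is moved at most three times afterwards. So this word $V$ sends both halves into $\{2^{-N}\le|x|\le6,\ |y|\le C|x|\}$.

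Now translate the right half horizontally at unit speed. When it has travelled $a-2^{-N}$ it lies in $\{x\ge c\sqrt{a^2+y^2}\}$. We can thus use the stream function $y\chi(x/\sqrt{a^2+y^2})$, cut off at a bounded distance, where $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[c,\infty)$. Its vector field is $C/a$-Lipschitz, so a displacement by a large constant takes $CN$ letters. Then undo $V$ on each half separately. The result fixes the left half and translates the right one. For $d>2$, multiply all stream functions by a cut-off in the other variables.

For (1), cut in this way along each hyperplane, keeping the pieces far apart, and apply the affine maps to the pieces. Cut again along all the image hyperplanes. Each piece is now a translate of a chamber of the image arrangement, minus a $Cw$-neighborhood of its walls. Move the pieces to where the cutting of that arrangement would put them, and undo that cutting.

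For (2), let $a,a'$ be the words given by (1) for $\phi,\phi'$, supported in a cube $\Omega$. Let $\psi$ be an exchange of a larger cube that fixes $\cube$ and translates $\Omega\setminus\cube$ off $\Omega$. Let $b$ be its word, and $a''=ba'b^{-1}$. Up to measure $Cw$, the word $a''$ equals $\phi'$ on $\cube$, preserves $\psi(\Omega\setminus\cube)$ and is the identity elsewhere. Likewise $a$ equals $\phi$ on $\cube$, preserves $\Omega\setminus\cube$ and is the identity elsewhere. So $[a,a'']$ agrees with $[\phi,\phi']$ up to $Cw$.
\end{proof}

We call \emph{basic} the following exchanges. Each is a product of boundedly many commutators from a bounded family, so it has a word as in (2).
\begin{enumerate}
\item[(a)] For each $A\in\SL(d,\R)$ with $\lambda(A)\le1$, some exchange with constant linear part $A$. Indeed, elementary shears modulo $1$ are exchanges, and $A$ is a bounded product of commutators of bounded products of elementary matrices.
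\item[(b)] Translations modulo $1$. These are products of commutators of translations with half-turns in coordinate planes.
\item[(c)] Permutations by translations of the cells of a grid of bounded size. They become even after subdivision.
\item[(d)] Finitely many given exchanges of dyadic boxes with linear part ${\rm diag}(4,1/4)^{\pm1}$ in a coordinate plane. The commutator of the baker's map with a quarter turn is such an exchange, and the others differ from it or its inverse by a map of type (c).
\end{enumerate}
Basic exchanges can be performed in all the cells of a grid at once with $C\log(1/w)$ letters and relative error $w$. It suffices to split the cells into boundedly many well separated families.

\begin{lemma}\label{lem:route}
Any permutation by translations of the cells of side $4^{-N}$ of $\cube$ agrees up to $w$ on $\R^d$ with a word of length $CN\log(N/w)$, supported in a fixed ball.
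\end{lemma}

\begin{proof}
Write the first coordinate $x$ and another coordinate $y$ in base $4$. Apply the baker's map that moves the first digit of $x$ to the front of $y$. Then, in every cell of side $4^{1-N}$, apply $(u_1u_2\dots;v_1v_2v_3\dots)\mapsto(v_2u_1u_2\dots;v_1v_3\dots)$. Both are of type (d). Their product keeps all digits after the $N$-th, and acts on the others by
\[
(x_1\dots x_N;y_1\dots y_N)\mapsto(x_2\dots x_Ny_N;x_1y_1\dots y_{N-1}).
\]
Iterating it $2N$ times for each choice of $y$ brings each of the $dN$ digits in turn to the position of $x_N$. There, maps of type (c) change it by a permutation depending arbitrarily on the other digits. By the rearrangeability theorem \cite{Be}, every permutation of a product of $k$ finite sets is a product of $2k-1$ permutations changing only the coordinates $1,2,\dots,k,\dots,2,1$ respectively. So $CN$ rounds of basic exchanges suffice. Perform each with error $w/CN$.
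\end{proof}

\subsection{Linear algebra}

\begin{lemma}\label{lem:steer}
Let $A\in\SL(d,\R)$ and let $\xi$ be symmetric and traceless with $\|\xi\|\le\eps$. Then $EA=Ae^\xi O$ for some $O\in\SO(d)$ and $E=I+O(\eps)$, uniformly in $A$.
\end{lemma}

\begin{proof}
By the singular value decomposition we may take $A$ positive diagonal with decreasing entries. Write $e^\xi O=T$ with $T=I+O(\eps)$ lower triangular. Conjugation by $A$ does not increase the entries of $T-I$, so $E=ATA^{-1}$ works.
\end{proof}

\section{Construction of gates}\label{sec:gates}

A \emph{periodic family} for a smooth $f$ is a nonempty invariant set $\Pi$, near which some power of $f$ is the identity, and which is a finite disjoint union of closed balls, each round in some smooth volume-preserving chart. Let $B_\eps(f,\Pi)$ be the set of smooth maps $\eps$-close to $f$ in $C^1$ and equal to $f$ near $\Pi$.

A \emph{system of gates} $G$ is a union of $n$ disjoint cubes with the same side $\rho$ and volume $v=\rho^d$. With $\tau$ the return time to $G$, put
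\[
\mm(g,G,t)=m\Big(\bigcup_{1\le i\le t}g^{-i}G\Big)=\int_G\min\{\tau,\lfloor t\rfloor\}\,dm .
\]
This number does not change when $g$ is replaced by $g^{-1}$.

\begin{proposition}\label{prop:gates}
Let $\Pi$ be a periodic family for $f$, and let $A\ge1$ and $\gamma_0>0$. For arbitrarily large $K$ there are a smooth map $g$ equal to $f$ near $\Pi$, gates $G$ away from $\Pi$, and a time $t$, such that
\begin{enumerate}
\item $n$, $1/\rho$, $t$ and $\|g^{\pm1}\|_{C^2}$ are at most $K$,
\item $\mm(g,G,t)\ge1-m(\Pi)-\gamma_0$,
\item for every word $W$ of length $A\log K$ supported in $G$, the map $Wg$ is conjugate to a map of $B_{O(\eps)}(f,\Pi)$, by a smooth map equal to the identity near $\Pi$.
\end{enumerate}
\end{proposition}

\subsection{Three perturbations}

\begin{lemma}\label{lem:shrink}
Let $G'$ consist of one subcube of relative volume $\theta$ in each gate. Let $D=t\,m(G)$, and let $K\ge\max\{D,1/\theta,1/\kappa\}$ be large. There is a word $S$ of length $C\log K$, supported at depth $\ge K^{-C}$ in $G$, such that
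\[
\mm(Sg,G',t')\ge\mm(g,G,t)-\kappa,\qquad t'\,m(G')=\theta D+16\kappa^{-2}\min\{D,n\}.
\]
The same holds with $gS$ in place of $Sg$, for another such word.
\end{lemma}

\begin{proof}
Push the set measured by $\mm(g,G,t)$ to its first entry points in $G$. This gives a measure of mass at most $1$ and density at most $t$. Start from it the ideal process of the return map. Some $y_i$ with $i<k=4/\theta\kappa$ lies in $G'$, except for a mass $\kappa/4$. The integral of $\tau(y_i)$ is at most $\min\{t,1/v\}$, since $\int_G\tau\le1$ and the density of $y_i$ is bounded by both $t$ and $1/v$. So the first $k$ returns take at most $4k\kappa^{-1}\min\{t,1/v\}=t'-t$ iterates, except for a mass $\kappa/4$. Lemma~\ref{lem:mixer} with parameter $4K^2$ adds an error $D/4K^2\le\kappa/4$, and some value of $S$ does as well as the mean. For the last assertion, apply the first to $g^{-1}$.
\end{proof}

Let $\chi(g)=\inf_\ell\frac1\ell\int\lambda(Dg^\ell)\,dm$.

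\begin{lemma}\label{lem:exp}
If $\Pi$ is a periodic family for $f$ and $\eta>0$, then some $g\in B_\eta(f,\Pi)$ has $\chi(g)<\eta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cut}, a small perturbation inside $\Pi$ creates, for each $k<d$, a periodic point whose $k$-th and $(k+1)$-th eigenvalues are non-real and conjugate, with modulus different from the others. This excludes dominated splittings on an open set. By (F1), (F4) and the upper semicontinuity of $\chi$, there are smooth $g_1$ arbitrarily near $f$ with $\chi(g_1)<\eta/4$.

Fix periodic families $\Pi\Subset\Pi_1\Subset\Pi_2$ with concentric balls. By Lemma~\ref{lem:ext} applied to $f^{-1}g_1$, there is $g_2$ near $f$, equal to $f$ on $\Pi_1$ and to $g_1$ outside $\Pi_2$. Let $Z$ be the closure of $\Pi_2\setminus\Pi_1$, and $Y$ the union of its $g_2$-orbits. The complement of $Y$ contributes less than $\eta/4$ to $\chi(g_2)$. Fix a small $w$ in advance. If $g_1$ is close enough to $f$, as many multiples of the period of $\Pi_2$ as we wish are slots near $Z$, with any prescribed precision. By Lemmas~\ref{lem:cut}(2) and~\ref{lem:real}, with smaller letters, we can then insert any rotation on the $(1-w)$-core of a tiny ball near $Z$ by an $\eta/2$-perturbation. This requires only that a fixed number of iterates of the ball be disjoint.

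For almost every $x\in Y$ and large $H$, the orbit visits $Z$ at times $jH/d+o(H)$, $0<j<d$. These times cut $Dg_2^H(x)$ into $d$ factors with singular values $\exp(\lambda_kH/d+o(H))$, where the Lyapunov exponents $\lambda_k$ have sum zero. Insert rotations that match the singular directions of consecutive factors with a cyclic shift. The new product has $\lambda=o(H)$.

Take a Rokhlin tower of height $H$ over the aperiodic points, with a base of typical points. Over the periodic points take towers whose height is the period; there the return derivative is the identity almost everywhere. Losing an arbitrarily small measure, we may assume that the bases consist of finitely many small balls. In the columns coming from $Y$, fill the levels of the chosen visits almost entirely with tiny disjoint balls and insert the rotations. The resulting map $g$ has the same towers. By subadditivity, $\chi(g)$ is at most the integral over the bases of $\lambda$ of the derivative from bottom to top, plus $\log\Lambda$ times the measure outside the towers. This is less than $\eta/2+Cw+o(1)$.
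\end{proof}

\begin{lemma}\label{lem:noise}
Let $\Pi$ be a periodic family for $g$. For large $T$ there is $g'\in B_{o(1)}(g,\Pi)$, with $C^2$ norm at most $e^{C\log^3T}$, such that the points $x,g'x,\dots,g'^Tx$ are $e^{-C\log^2T}$-separated for all $x\notin\Pi$ outside a set of measure $o(1)$.
\end{lemma}

\begin{proof}
For each scale $\sigma_k=2^{-k}T^{-2}$, $0\le k\le\log^3T$, take balls of radius $\sigma_k$ with bounded overlap whose halves cover the points at distance $\ge10\sigma_0$ from $\Pi$. Translate each ball by an independent vector, uniform in $B(0,\sigma_k/T)$, cutting off in the doubled ball. Let $\psi$ be the product, smaller scales acting first, and $g'=g\psi$. Let $x_q=g'^qx$ with $x$ distributed according to $m$. We discard the orbits that start outside $\Pi$ and come $10\sigma_0$-close to it, which have measure $O(1/T)$. Put
\[
s(q,p)=\min\{\sigma_0,\ \dist(x_q,x_{q-j})\colon1\le j\le\min(p,q)\}.
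\]
Suppose $s=s(p,p)$ exceeds $20$ times the smallest scale. Choose, as a function of $s$ and $x_p$, a ball of radius between $s/40$ and $s/20$ whose half contains $x_p$. Its vector has no influence on $x_0,\dots,x_p$. The maps applied after it preserve volume, so $x_{p+1}$ has conditional density at most $C(T/s)^d$. Thus $\dist(x_{p+1},x_0)<T^{-3}s$ has probability at most $CT^{-4}$. By stationarity, outside an event of probability $CT^{-2}$ this happens for no subsegment of the orbit. Since $s(q-1,p)\ge s(q,p)/\Lambda$, we obtain
\[
s(q,p+1)\ge T^{-4}s(q,p)
\]
as long as these numbers stay above $e^{-\frac12\log^3T}$.

Let $s_p=\min_{q\le T}s(q,p)$. Two points within $s_p/2$ of $x_q$ have indices more than $p$ apart, so at most two of them are among the $2p$ predecessors of $x_q$. Hence $s_{2p}\ge T^{-8}s_p/2$. Together with $s_1\ge T^{-6}$ this gives $s_T\ge e^{-C\log^2T}$. Fubini's theorem provides $\psi$.
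\end{proof}

\subsection{Proof of Proposition~\ref{prop:gates}}

Fix a small $\gamma$. In this proof \emph{most} points means the points of $M\setminus\Pi$ outside a set whose measure tends to zero with $\gamma$.

Let $\beta=\eps/(100\log\Lambda)$. By Lemma~\ref{lem:exp} we may assume $\int\lambda(Df^{\ell_0})<\gamma\beta\eps\ell_0$ for some $\ell_0$. With a large constant $C_1$, put
\[
c_0=\frac1{4\ell_0},\qquad a=\frac{c_0}{C_1A},\qquad\eta=\frac a{C_1}\le\beta .
\]
By Lemma~\ref{lem:exp} again we may also assume $\int\lambda(Df^{\ell_1})<\gamma\eta^2\ell_1$ for some $\ell_1$. We say that $x$ is \emph{$b$-good at time $i$} for $g$ if, among its first $i$ iterates, at most $b\beta i$ satisfy $\lambda(Dg^{\ell_0})>\eps\ell_0/2$ and at most $b\eta i$ satisfy $\lambda(Dg^{\ell_1})>\eta\ell_1$. By the maximal ergodic theorem most points are $1$-good at all times for $f$, even with both thresholds halved. Let $N$ be large.

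\begin{lemma}\label{lem:slots}
Suppose that $y$ is $3$-good for $g$ at all times $N\le i\le H$, that $\|D^2g\|\le1/r$, and that the balls $B(g^iy,r)$, $0\le i\le H$, are small and disjoint. There is an $O(\eps)$-perturbation $g'=hg$, with $h$ supported in the balls $U_i=B(g^iy,re^{-ai})$, $1\le i\le H$, such that the following holds for $N\le i\le H$. The ball $B=B(y,re^{-2ai})$ satisfies $g'^jB\subset U_j$ for $j\le i$, and at least $c_0i$ of the times $1\le j\le i$ are slots for it, with precision $\eps/4$.
\end{lemma}

\begin{proof}
Orient the charts along the orbit and let $A_j=Dg^j(y)$. Cutting into blocks of length $\ell_1$ and single bad steps gives $\lambda(A_j)\le C\eta i$ for $j\le i$. Lemma~\ref{lem:steer} allows us to replace $A_j$ by $F_j=A_jZ_j$, where $Z_{j+1}\in Z_je^{\xi_j}\SO(d)$ and $\|\xi_j\|\le\eps$. We realize the corrections by maps that are linear on the halves of the balls $U_j$.

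At time $j$, if $\lambda(Dg^{\ell_0}(g^jy))>\eps\ell_0/2$, make one step without correction. Otherwise write $A_{j+\ell_0}Z_j=Oe^\xi$ in polar form. Use the next $\ell_0$ steps to reach $Z_je^{-s\xi}\SO(d)$, with $s=\min\{1,\eps\ell_0/\|\xi\|\}$. Such a block either ends with $F$ orthogonal or lowers $\lambda(F)$ by $\eps\ell_0/2$. Up to time $i$ there are at least $i/2\ell_0$ blocks, and the single steps raise $\lambda(F)$ by at most $3\beta i\log\Lambda$ in total. So at least $c_0i$ blocks end with $F$ orthogonal.

For $0\le s\le1$ we have $e^{-2s\xi}\le(1-s)I+se^{-2\xi}$, hence
\[
Z_je^{-2s\xi}Z_j^T\le(1-s)Z_jZ_j^T+s(A_{j+\ell_0}^TA_{j+\ell_0})^{-1}.
\]
By induction $\lambda(Z_j)$ and $\lambda(F_j)$ are at most $C\eta i$ for $j\le i$. Read in the frames $F_j$, each step of $g'$ along the orbit of $B$ has derivative within $e^{(C\eta-2a)i}$ of the identity. The sum of these $i$ errors is small when $N$ is large.
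\end{proof}

\emph{Step 1: cores.} Let $N'=\lceil N/\gamma\eta\rceil$. Let $p$ be the density of the balls of radius $e^{-2aN}/2$ centered on a cubic lattice of mesh $10\Lambda^N$, and let $t_0=N'/\gamma p$. By Lemma~\ref{lem:noise} we may assume that most points have no period $\le t_0$. Take a Rokhlin tower of height $N'$, away from $\Pi$, that contains most points and whose base consists of very small balls centered at good points. Most orbits visit at least $t_0/2N'$ different base balls within time $t_0$.

In each base ball take an independently and uniformly shifted lattice of mesh $10\Lambda^Nr$. Apply Lemma~\ref{lem:slots} with $H=N$ at all its points not too close to the boundary. Call the new map $g_1$, and call \emph{cores} the balls of radius $re^{-2aN}/2$ about these points. As $r\to0$, most orbits keep their sequence of base balls up to time $t_0$. At each visit they hit a core with conditional probability $p$. So, for suitable shifts, most points reach a core within time $t_0$, and the cores have measure at most $2/\gamma t_0$. Each doubled core has $c_0N$ slots. The image of a core point at the last of them is its \emph{exit}.

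\emph{Step 2: long orbit segments.} Let $H$ be very large, and let $g_2$ be given by Lemma~\ref{lem:noise} for $g_1$ and $T=H^5$. The conclusions of Step 1 persist. Only $N$ levels out of $N'$ were modified, so most points are $1$-good at all times for $g_2$.

Suppose such a point reaches a core point $y$ within time $t_0$. Then the exit of $y$ is $3$-good at all times $i\ge t_0$. It is also $3$-good at the times $N\le i\le t_0$, because it shadows the $f$-orbit of the center of a base ball, and meets the modified levels only once every $N'$ steps. Call a core point \emph{admissible} if its exit is $3$-good at all times $\ge N$ and its first $N+H$ iterates are $e^{-C\log^2H}$-separated. Most points reach an admissible point within time $t_0$.

Let $\rho_0=e^{-\sqrt H}$. Partition $M$ into cells of diameter at most $\rho_0/4$ and measure at least $c\rho_0^d$. Choose an admissible $y$ in each cell that contains one. Surround its iterates by balls, of radius $C_N\rho_0$ up to the exit, and of radius $\rho_0e^{-a(N+i)}$ at the $i$-th iterate of the exit, $1\le i\le H$. Here $C_N$ denotes constants independent of $H$. Two cells \emph{conflict} if some of their balls meet.

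The radii decay faster than the derivatives grow. So, pulling back, a conflict forces one of the two chosen points to be $C_N\rho_0$-close to the orbit segment of the other. The number of conflicts is thus at most $C_NH$ times the number of cells. Discard the cells with more than $H^2$ conflicts, which have total measure $O(1/H)$. By Markov's inequality, most orbits meet at least $H^3/3\gamma$ different remaining cells within time $t_1=t_0H^3/\gamma$.

Select each remaining cell independently with probability $H^{-3}$, and delete the selected cells that conflict with one another. Let $G_0$ consist of the cubes of side $\rho_0$ centered at the surviving points $y$. The first selected cell on an orbit survives with probability $1-O(1/H)$. So, for a suitable selection, most points enter $G_0$ within time $t_1$, and $D_0=t_1m(G_0)\le C\gamma^{-3}$.

Apply Lemma~\ref{lem:slots} at each exit with $r=\rho_0e^{-aN}$, and call the result $g_3$. The orbits affected within time $t_1$ have measure at most $CD_0e^{-aN}/a$, which is negligible. Each gate now has $c_0N$ slots valid on all of it. For every $N\le i\le H$ it has $c_0i$ further slots valid on $B(y,\rho_0e^{-3ai}/2)$.

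\emph{Step 3: shrinking.} Let $\log K_0=c_0N/C$, $K_j=K_0^{2^j}$ and $\kappa_j=2^{-j}\gamma$. Apply Lemma~\ref{lem:shrink} repeatedly, with concentric gates $G_{j+1}\subset G_j$ and $\theta=1/K_j$, obtaining words $S_j$. This is allowed since $D_{j+1}\le17D_j/\kappa_j^2$ stays below $K_{j+1}$ for large $N$. The total loss is at most $2\gamma$.

The word $S_0$ fits in the first $c_0N$ slots. The words $S_1,\dots,S_j$ fit in the slots given by $i=C2^jN$. These are valid on $G_j$, whose side is $\rho_0K_0^{-(2^j-1)/d}$, because $a\le c_0/C_1$. Stop at the first $j$ for which the side is less than $\rho_0e^{-4aH}$. At most $CaH$ slots have been used, and at least $c_0H/2$ remain, all valid on $G_j$. Take $G=G_j$ and $g=S_{j-1}\cdots S_0g_3$. Then (1) holds with $K=e^{CaH}$, and (2) holds if $\gamma$ is small. Finally $A\log K\le c_0H/2$ for large $C_1$, so Lemma~\ref{lem:real} gives (3). \qed

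\section{Periodic orbits through the gates}\label{sec:periodic}

\begin{proposition}\label{prop:per}
There is $A$, depending only on $M$ and $\eps$, with the following property. Let $\gamma>0$, and let $g_*,G_*,t_*$ satisfy condition (1) of Proposition~\ref{prop:gates} with $K$ large enough. Then there is a word $W$ of length $A\log K$, supported in $G_*$, such that a power of $Wg_*$ is the identity on an open set of measure at least $\mm(g_*,G_*,t_*)-10\gamma$, contained in $\bigcup_ig_*^iG_*$.
\end{proposition}

Let $L=A\log K$. A map is \emph{attainable} if it is conjugate to $Wg_*$, with $W$ as above, by a smooth map supported in $\bigcup_ig_*^iG_*$. Notice that $W_1gW_2$ is conjugate to $W_2W_1g$.

\subsection{Creating islands}

A \emph{station} consists of a smooth map $g$, a union $F$ of $n$ disjoint cubes with coordinates $(-r,r)^d$, and a \emph{capacity} $\ell$, such that
\begin{itemize}
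\item the first return of $g$ to $F$ is the identity outside the closed positive orthants,
\item $Wg$ is attainable for every word $W$ of length $\ell$ supported in $F$.
\end{itemize}
Its gates $Q$ are the cubes $(0,\alpha r)^d$. The constant $\alpha$ is so small that the words of Lemmas~\ref{lem:exch} and~\ref{lem:route} for $Q$ are supported in $F$.

\begin{lemma}\label{lem:island}
If $A$ is large, there are a station of capacity $L/2$ and a time $t$ with $\mm(g,Q,t)\ge\mm(g_*,G_*,t_*)-2\gamma$ and $t\,m(Q)\le K^C$.
\end{lemma}

\begin{proof}
We first remove gates. Consider the ideal process for the return map to $G_*$, and initially keep all gates. As long as some kept gate has probability more than $1/100n$ of leading to another kept gate before returning to itself, drop it. By Kac's formula the mean time between visits to a gate is at most $1/v$. By Wald's identity a dropped gate leads to a gate kept at that moment in mean time at most $100n/v$. So every gate leads to the final set $G_0$ of kept gates in mean time at most $100n^2/v$.

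Insert the words of Lemma~\ref{lem:mixer}, with parameter $K^C$, in the dropped gates only. By Markov's inequality, for some choice the new map $g$ has two properties, with $t=K^C$. First, $\mm(g,G_0,t)\ge\mm(g_*,G_*,t_*)-\gamma$. Second, half of the points of each kept gate return first to that same gate, within time $t$. Choose in each kept gate one such return with both ends at depth $\ge c$.

Let $K_1=K^{C_2}$ with $C_2$ large, and let $K_1^{-C_3}$ be the depth given by Lemma~\ref{lem:shrink} for the parameter $K_1$. In each gate $(0,\rho)^d$ let $p_0=\frac12\rho K_1^{-C_3}(1,\dots,1)$. Compose $g$ on both sides with words of length $C\log K$, supported in the gates, that carry $p_0$ to the start of the chosen return and its end to $p_0$. Such words are made of cut-off translations with radius proportional to the depth, and of a cut-off rotation. They do not change $\mm(g,G_0,t)$.

Now $p_0$ is periodic. We choose the two rotations so that its return derivative $J_0$ is a diagonal matrix times the cyclic permutation of the coordinates. Then $J_0^d=\pm I$. By Lemma~\ref{lem:cut}(1), one more letter makes the return map affine on a ball of radius $K^{-Ct}$. Let $p=p_0+se_1$, with $s=K^{-Ct}$ for a larger $C$. All other returns of $p$ have first coordinate at most that of $p_0$. So there is a periodic cube centered at $p$, of side $K^{-Ct}$, whose other returns avoid both it and the positive orthant at $p$.

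For $j\ge1$ let $G_j$ consist of the cubes $p+(0,\rho K_1^{-j/d})^d$. Apply Lemma~\ref{lem:shrink} to $G_{j+1}\subset G_j$ for $0\le j<j_*$, with $\theta=1/K_1$ and $\kappa=K_1^{-1/3}$. Take $j_*=Ct\le K_1^{1/4}$ so large that the cubes $F$ associated with $Q=G_{j_*}$ lie in the periodic cubes. The number $D$ stays below $K_1$, and the total loss is at most $\gamma$. The words $S_j$ do not touch the orbits of the points of $F$ outside the positive orthants.

It remains to count letters. There is a constant $b$ such that $S_j$ is supported away from $G_{j+b}$ for $j\ge1$. Divide these indices into consecutive blocks of length $b$. Use the form $Sg$ of Lemma~\ref{lem:shrink} in the even blocks and the form $gS$ in the odd ones. Different blocks on the same side have disjoint supports. So the whole product on each side has length $Cb\log K_1$, whatever the value of $j_*$. In all we have used $C\log K\le L/2$ letters.
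\end{proof}

\subsection{Increasing the capacity}\label{sec:conv}

Let $(g,F,\ell)$ be a station. In each cube of $F$ take a fine grid with one cell $e_0$ centered at the origin. Consider the cells contained in $F$ whose centers have nonpositive coordinates, and order them as a path of $q$ adjacent cells. Only $e_0$ meets the positive orthant. Given $\kappa>0$, the \emph{rigid part} of a cell is the set of its points of depth more than $\kappa$.

The rigid parts of two adjacent cells can be exchanged by a half-turn, using a word supported in the two cells whose length $C(\kappa)$ does not depend on their size. For this, take a planar Hamiltonian flow whose orbits are homothetic centrally symmetric rounded rectangles with a common period. Cut it off near the center, near the boundary and in the other variables.

Let $\Sigma$ make these exchanges along the odd edges of the path and then along the even ones. It permutes the $q$ rigid parts cyclically by isometries. Also $\Sigma^q$ is the identity on them, as every edge is crossed once in each direction. Let $F'$ be the union of the rigid parts of the cells $e_0$, and $Q'$ the corresponding gates.

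Cut a word $V$ of length $(q-1)\lfloor\ell/2\rfloor$, supported in $F'$, into $q-1$ parts. Place them in the other cells in the order in which $F'$ visits them. Together they form a single word $h_V$ of length $\ell/2$. Under $gh_V\Sigma$, a point $x\in F'$ travels through all the cells and then continues along the $g$-orbit of $Vx$.

Take $\kappa=1/10$ and a grid for which $Q'$ has relative volume $\theta=e^{-\sqrt\ell}$ in $Q$. Orbits that enter $Q$ do not meet the support of $\Sigma$ earlier, so $\mm(g\Sigma,Q,t)\ge\mm(g,Q,t)$. Let $S$ be given by Lemma~\ref{lem:shrink} for $g\Sigma$ and $Q'\subset Q$, and put $g'=Sg\Sigma$. As in Lemma~\ref{lem:real}, $Vg'$ is conjugate to $Sgh_V\Sigma$. So, provided that $S$ and $\Sigma$ have total length at most $\ell/2$, the pair $(g',F')$ is a station with capacity
\[
\ell'=(q-1)\lfloor\ell/2\rfloor,\qquad c\,\ell/\theta\le\ell'\le\ell/\theta .
\]

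Starting from Lemma~\ref{lem:island}, repeat this $J$ times. Allow a loss $2^{-j}\gamma$ at the $j$-th step and a loss $\gamma$ at the last one. The capacities grow like a tower of exponentials, so the proviso holds at every step if $A$ and $K$ are large.

From now on $(g,F,\ell)$ is the last station, $v$ is the volume of each of its gates, and $R$, $\tau$ are the return map and return time to $Q$. We write $C_J$ for quantities growing at most exponentially with $J$, at a rate that may depend on all other data. Then
\begin{equation}\label{eq:station}
\begin{gathered}
\mm(g,Q,t)\ge\mm(g_*,G_*,t_*)-5\gamma,\qquad t\,m(Q)\le20n/\gamma^2,\\
1/C_J\le\ell v\le1,\qquad C_J/\log\ell\to0\quad\text{as }J\to\infty .
\end{gathered}
\end{equation}

By induction, visits to the cubes of an earlier station of capacity $\ell_j$ are at least $\ell_j/L$ iterates apart, and at most $\ell_j$ letters were inserted there. So $R$ is locally a product of $C_J\tau$ maps, each a letter or $g_*$, with $C^2$ norm at most $e^\ell$. Thus
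\begin{equation}\label{eq:bounds}
\lambda(DR)\le C_J\tau,\qquad\|D^2R\|\le e^{\ell+C_J\tau}.
\end{equation}
Discontinuities of $R$ come from orbits meeting $\partial Q$. Hence, for $s\ge\ell$, the map $R$ is smooth on the ball of radius $e^{-C_Js}$ about every point of $\{\tau\le s\}$, except for a set of relative measure $e^{-s}$.

\subsection{Proof of Proposition~\ref{prop:per}}

Fix $\kappa$ small in terms of $n$ and $\gamma$, and let $J$ be large.

\emph{Choice of scale.} Let $\E$ denote the mean over $Q$. Since $\E(\tau v)\le1$,
\[
\sum_k2^k\,\E\min\{2^{-k}\tau v,1\}^2\le4 .
\]
The sum of $1/k$ over $\log^2\ell\le k\le\ell^{1/4}$ exceeds $\frac15\log\ell$. So for some $k$ in this range the $k$-th term above is at most $20/(k\log\ell)$. Put $s=2^k/v$ and $T=C_Jk2^k$, with $C_J$ to be taken large. Then $s\ge\ell$ and $\log s\le2k$. By \eqref{eq:station},
\begin{equation}\label{eq:scale}
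T\,\E\min\{\tau/s,1\}^2\to0\quad\text{as }J\to\infty .
\end{equation}

\emph{Diagonal returns.} Divide $Q$ into cells of side $e^{-C_Js}$, and consider those on which $R$ is smooth and $\tau\le s$. By \eqref{eq:bounds} and Lemma~\ref{lem:cut}(1), one letter makes $R$ affine on them at depth $\ge T^{-3}$. Write the linear part as $O_1\Delta O_2$, with $\Delta$ diagonal and $O_i\in\SO(d)$. Precompose on each cell with a basic exchange with linear part $O_2^{-1}$. Postcompose, on the cells of a finer grid contained in its image, with basic exchanges with linear part $O_1^{-1}$.

We get a measure-preserving bijection $\Phi$ of $Q$. Outside $\{\tau>s\}$ and a set of relative measure $CT^{-3}$, it is affine on balls of radius $e^{-C_Js}$. Its linear part there is ${\rm diag}(\pm e^{b^1},\dots,\pm e^{b^d})$, with $\sum_ib^i=0$ and $|b|\le C_J\tau$.

\emph{Cancellation.} Carry out the construction of $\Sigma$ in section~\ref{sec:conv} with the present $\kappa$, and with $Q'$ of relative volume $1/T$ in $Q$. Divide the gates $Q$ into cells whose relative side is a power of $4$ close to $T^{-10}$. Define a random bijection $S$ as follows. It permutes the cells of each gate uniformly. Then, independently in each cell, it applies a basic exchange whose linear part $\omega$ is uniform among the signed permutation matrices in $\SO(d)$, followed by a uniform translation modulo the cell. Let $S'$ be an independent copy, and $\Psi=S'\Phi S$.

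Follow a uniform point of $Q'$ for $T/\sqrt\kappa$ steps of $\Psi$. A cell met for the first time sends the point to a uniform position among the unused cells, independent of $\omega$. As in Lemma~\ref{lem:mixer}, repetitions have probability $O(T^{-2})$. So we may compute as if every application of $S$ or $S'$ drew a fresh uniform position in the gate and a fresh $\omega$. The return time $\nu$ to $Q'$ is then geometric with mean $T$, and the points at which $\Phi$ is applied are uniform in $Q$. By \eqref{eq:scale} they all avoid the exceptional set of $\Phi$ with probability tending to one.

The derivative along the orbit is then a monomial matrix. The logarithms of the moduli of its entries form the vector $\sum_j\pi_j(b_j)$, where the $\pi_j$ are independent uniform permutations of the coordinates, independent of the $b_j$. The terms have mean zero. By Kolmogorov's inequality and \eqref{eq:scale}, all partial sums are at most $C_Js$ with probability tending to one.

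We can therefore fix $S$ and $S'$ with two properties.
\begin{enumerate}
\item[(i)] Outside a fraction $\kappa$ of $Q'$, we have $\nu\le T/\sqrt\kappa$, and the return map $\Psi'$ to $Q'$ is affine on balls of radius $e^{-C_Js}$, with $\lambda(D\Psi')\le C_Js$.
\item[(ii)] $\int_{Q'}\min\{\nu,T/\sqrt\kappa\}\,dm\ge(1-\kappa)m(Q)$.
\end{enumerate}
For (ii) we use that this integral never exceeds $m(Q)$, so that Markov's inequality applies to the difference.

\emph{Closing.} Let $N=C_Js$ with $C_J$ large. Consider the cells of side $e^{-N}$ of $Q'$ on which $\Psi'$ is as in (i). On each, let $V_1$ be a product of at most $N$ basic exchanges with total linear part $(D\Psi')^{-1}$, up to the reflection in the first coordinate if orientation is reversed. Outside a fraction $C\kappa$ of $Q'$, the map $\Psi'V_1$ is a translation, possibly composed with that reflection, on the cells of a grid of side $e^{-CN}$. By Lemma~\ref{lem:cut}(1), a letter $V_2$ translates the rigid parts of these cells slightly, so that $\Psi'V_1V_2$ respects a still finer grid, of relative side $4^{-N'}$ with $N'\le CN$.

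Thus $\Psi'V_1V_2$ sends all but a fraction $C\kappa$ of the cells of the last grid isometrically onto cells. Regard each of them as an edge from its gate to the gate of its image. Remove simple cycles from this graph until none is left. The remaining edges form paths of length less than $n$, whose number is the total excess of outgoing over incoming edges. So the cycles contain all but a fraction $Cn\kappa$ of the cells. Let $V_3$ be a permutation of the cells of each gate that sends the image of every edge of a cycle to the next edge. With $V=V_1V_2V_3$, the map $\Psi'V$ is periodic, with periods at most $2n$, on an open set filling all but a fraction $Cn\kappa$ of $Q'$.

\emph{Realization.} By Lemmas~\ref{lem:exch} and~\ref{lem:route}, $V$ agrees on $F'$, up to $\kappa\,m(Q')$, with a word of length
\[
CN\log(N/\kappa)\le C_Jk2^k/v\le C_Jk2^k\ell .
\]
This bound does not involve the constant in the definition of $T$, and $q\ge cT$. So for a suitable choice of that constant the word is executed by a word $h_V$ of length $\ell/2$. The maps $S$, $S'$ and the corrections defining $\Phi$ agree on $F$, up to $\kappa\,m(Q')$, with words of total length $C\log^2T$. Together with $\Sigma$ they take fewer than $\ell/2$ letters. Apply in turn $\Sigma$, $h_V$, the words preceding $R$ in $\Psi$, then $g$, and then the words following $R$. This defines an attainable map.

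Compare its orbits with those of $\Psi V$. They can differ only after meeting the part of the cells $e_0$ outside $F'$, or the sets on which the words fail to agree with the maps they replace. These sets have measure at most $C\kappa\,m(Q')$, and each periodic orbit visits $Q'$ at most $2n$ times. So the periodic orbits survive on an open set filling all but a fraction $Cn\kappa$ of $Q'$. By (ii) they pass through all but a fraction $Cn\sqrt\kappa$ of $Q$. Counting the $g$-orbit segments that leave these points, we find that they fill a measure at least
\[
\mm(g,Q,t)-Cn\sqrt\kappa\;t\,m(Q).
\]
By \eqref{eq:station} and the choice of $\kappa$, this exceeds $\mm(g_*,G_*,t_*)-6\gamma$. Discarding the largest periods gives a common period. \qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:rigid}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

If $g$ is almost everywhere periodic, then $Dg^q=I$ at a density point of the fixed set of some power $g^q$. So $g$ has no dominated splitting. Since domination is an open condition, neither has a limit of such maps.

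Conversely, let $f$ have no dominated splitting. By (F2) this includes the case $h_m(f)=0$. By (F2) and (F3), $f$ is close to a map with a periodic point whose return derivative is the identity. Smooth it by (F4). Using Lemma~\ref{lem:cut}(1), close the orbit again, restore the derivative, and then remove the nonlinear terms on a tiny ball. We obtain a smooth $f_0$, as close to $f$ as we wish, with a periodic family $\Pi_0$.

Suppose that $\Pi_k$ is a periodic family for $f_k$. Apply Propositions~\ref{prop:gates} and~\ref{prop:per}, with $\eps$ arbitrarily small and $\gamma_0=\gamma=(1-m(\Pi_k))/100$. They give a smooth $f_{k+1}$, arbitrarily close to $f_k$ and equal to it near $\Pi_k$. A power of $f_{k+1}$ is the identity on an open subset of $M\setminus\Pi_k$ of measure more than $\frac34(1-m(\Pi_k))$. On that set the least period is locally constant almost everywhere. By Vitali's covering theorem, finitely many disjoint orbits of closed balls fill most of it. Adding them to $\Pi_k$ gives a periodic family $\Pi_{k+1}$ with
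\[
1-m(\Pi_{k+1})\le\tfrac12(1-m(\Pi_k)).
\]
If the perturbations decrease fast enough, $f_k$ converges in $\Diff^1_m(M)$ to a map close to $f$. The limit equals $f_k$ on $\Pi_k$, so every point of the full measure set $\bigcup_k\Pi_k$ is periodic. \qed

\subsection{Proof of Theorem~\ref{thm:rigid}}

Let $\mathcal D$ be the open set of maps with a dominated splitting, and
\[
\mathcal O_k=\Big\{f\colon\int\dist(f^qx,x)\,dm<1/k\text{ for some }q\ge k\Big\}.
\]
The set $\mathcal O_k$ is open. It contains every almost everywhere periodic map, as one sees by taking for $q$ a large factorial. By Theorem~\ref{thm:main}, $\mathcal D\cup\mathcal O_k$ is dense. So a generic $f\notin\mathcal D$ has iterates $f^{q_k}$ converging to the identity in measure, and is rigid.

A rigid map is not mixing. Moreover, $z^{q_k}\to1$ in $L^2$ of each of its spectral measures, and the Riemann--Lebesgue lemma excludes an absolutely continuous part. Finally, a conservative surface diffeomorphism with a dominated splitting is Anosov, and the only surface carrying such a map is the torus (see \cite{ACW}). \qed

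\end{document}
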